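\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{condition}[theorem]{Condition}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\Ex}{\mathop{\mathbb{E}}\nolimits}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\nm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\NP}{\textnormal{\textbf{NP}}}
\newcommand{\BQP}{\textnormal{\textbf{BQP}}}

\title{Preparing quantum Gibbs states up to the hardness threshold}
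\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider any quantum Hamiltonian with two-body terms of norm at most $1$ on a graph of maximum degree $\Delta$.
We give polynomial-time quantum algorithms that prepare its Gibbs state and approximate its partition function at every inverse temperature $\beta\le(1-\eps)/\Delta$, once $\Delta$ is large in terms of $\eps$ and the local dimension.
The constant $1$ is optimal, since both tasks are \NP{}-hard at $\beta=(1+\eps)/\Delta$.
In the same range, we show that a quantum Glauber dynamics has a spectral gap independent of the number of sites.
The proof adapts the pairwise correlation method of Guo and Zhang to non-commuting interactions.
\end{abstract}

\maketitle

\section{Introduction}

A quantum spin system on a graph $G=(V,E)$ has a copy of $\mathbb{C}^q$ at each of its $n$ vertices, and a Hermitian matrix $h_{jk}$ of norm at most $1$ acting on the two ends of each edge $jk$.
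Its Hamiltonian, partition function and Gibbs state at inverse temperature $\beta$ are
\begin{align*}
  H:=\sum_{jk\in E}h_{jk},\qquad Z:=\tr e^{-\beta H},\qquad \rho:=e^{-\beta H}/Z.
\end{align*}
Preparing $\rho$ and approximating $Z$ are the quantum versions of sampling and approximate counting.
We ask at what temperature they become hard on graphs of maximum degree $\Delta$.

When all the $h_{jk}$ are diagonal, the system is classical and the answer is $\beta\approx1/\Delta$.
Dobrushin's condition \cite{Dob68} gives rapid mixing for $\beta\Delta<1$, whereas the anti-ferromagnetic Ising model is \NP{}-hard for $(\Delta-1)\tanh\beta>1$ \cite{SS14,GSV16}.

For non-commuting terms, the order $1/\Delta$ is known to be correct, but the constant has remained open.
Expansion methods approximate $Z$ at high temperature \cite{HMS20,MH21}, with Mann and Helmuth \cite{MH21} covering $\beta\le1/(e^4\Delta)$.
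High-temperature Gibbs states can be prepared through a decomposition into product states \cite{BLMT24}, or by running a quantum Markov chain \cite{RFA25,BLMT26}.
Recent mixing results allow all-to-all interactions \cite{Ber26} or arbitrary external fields \cite{BMT26}, or assume a condition of Dobrushin--Shlosman type \cite{RF26}.
To our knowledge, none of these general results reaches the hardness threshold.
Sharp transitions have been obtained for the transverse-field Ising model, which has a representation with nonnegative weights; see \cite{Vuo26} and the references there.

Our main result determines the constant.

\begin{theorem}\label{thm:main}
For every $q\ge2$ and $\eps\in(0,1)$ there is $\Delta_0$ with the following property.
Suppose that $\Delta\ge\Delta_0$ and $0\le\beta\le(1-\eps)/\Delta$.
Given a quantum spin system of maximum degree at most $\Delta$ and $\xi\in(0,1)$, a quantum algorithm can
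\begin{enumerate}
  \item prepare a state within trace distance $\xi$ of $\rho$;
  \item output, with probability at least $3/4$, an estimate of $Z$ that is correct up to a factor $e^{\pm\xi}$.
\end{enumerate}
The running time is polynomial in the input size and $1/\xi$, with an exponent independent of $q$, $\eps$ and $\Delta$.
\end{theorem}

The terms need not commute or be stoquastic, and $\Delta$ may grow with $n$.
The matching lower bound is a direct consequence of the classical hardness results.

\begin{proposition}[\cite{SS14,GSV16}]\label{prop:hard}
Fix $\Delta\ge3$ and $\beta$ with $(\Delta-1)\tanh\beta>1$, and let $q=2$.
Neither task in Theorem~\ref{thm:main} has a polynomial-time quantum algorithm unless $\NP\subseteq\BQP$.
\end{proposition}

Hence, unless $\NP\subseteq\BQP$, two-body systems of qubits have their computational phase transition at $\beta=(1+o(1))/\Delta$.
To first order, the hardest quantum interactions are the classical ones.

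Theorem~\ref{thm:main} comes from a Poincar\'e inequality, which we prove for weighted interactions.
Here we absorb $\beta$ into $H$, so that $\rho=e^{-H}/\tr e^{-H}$.

\begin{condition}\label{cond}
The Hamiltonian is $H=\sum_{j<k}h_{jk}$ with $\nm{h_{jk}}\le w_{jk}$.
The matrix $W=(w_{jk})$ is symmetric with zero diagonal, its row sums are at most $1-\eps$, and its entries are at most $\eta$.
\end{condition}

Write $\nm{\cdot}_2$ for the Hilbert--Schmidt norm, and let $\nm{X}_\rho:=\nm{\rho^{1/4}X\rho^{1/4}}_2$.
Let $\mathcal{Y}_j$ be a Hilbert--Schmidt orthonormal basis of the Hermitian $q\times q$ matrices, acting on site $j$.

\begin{theorem}\label{thm:poincare}
For every $q\ge2$ and $\eps\in(0,1)$ there are $\eta,C>0$ such that, under Condition~\ref{cond}, every matrix $X$ on $(\mathbb{C}^q)^{\otimes n}$ satisfies
\begin{align*}
  \nm{X-\tr(\rho X)I}_\rho^2\le C\sum_{j=1}^n\sum_{y\in\mathcal{Y}_j}\nm{[y,X]}_\rho^2 .
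\end{align*}
\end{theorem}

It follows that a quantum Glauber dynamics has a constant spectral gap; see Theorem~\ref{thm:glauber}.

Our results are sharp only as $\Delta\to\infty$.
We make no attempt to estimate $\Delta_0$, and the exact threshold for a given $\Delta$ remains open.
External fields are covered only when they can be absorbed into the terms $h_{jk}$ within the norm bound.

\subsection{Technical overview}

Guo and Zhang \cite{GZ26} bound the spectral gap of a classical Gibbs sampler by squaring its generator.
Each cross term involves two blocks and is controlled by their maximal correlation under the worst pinning.
If $R$ is the matrix of these correlations, the gap is at least $1-\nm{R}$.
They use this for the hard-core model on planar graphs.
What matters for us is that the argument takes place in a Hilbert space, needs no coupling, and loses no constant factor.

We square an operator $K=\sum_xA_x^*A_x$ whose kernel is spanned by $\rho^{1/2}$.
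The $A_x$ commute with each other, and the cross terms reduce to the commutators $[A_x,A_{x'}^*]$.
These play the part of the pairwise correlations.
They are operators, and their dependence on the remaining sites corresponds to the dependence on the pinning.
We do not know how to bound them with the right constant in the worst case.

However, the square contains a further nonnegative term, which charges for energy with respect to $K$.
We show that states of low energy look locally like the mean-field product state, so the commutators only need to be evaluated in that one state.
This gives a scalar matrix $\cC$, which replaces $I-R$.
Both the statement about low energy states and the positivity of $\cC$ come from a stability estimate for the mean-field equations in complex time (Lemma~\ref{lem:stability}).
The idea behind it is that a product state of zero energy yields a bounded analytic function on a cylinder, and such a function is constant.

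Several other ingredients are borrowed.
Squaring a generator goes back to Bakry and \'Emery \cite{BE85} and Knabe \cite{Kna88}.
Chen and Liu \cite{CL26} make use of the nonnegative terms in the square to sample colourings.
Bergamaschi and Chen \cite{BC25} study the quadratic form in Theorem~\ref{thm:poincare} for spin chains.
Our reduction to product states follows Brand\~ao and Harrow \cite{BH16}, with the pinning argument of \cite{Mon08,RT12}.

\section{Gibbs state preparation below the threshold}

In this section we prove Theorems~\ref{thm:main} and~\ref{thm:poincare}, assuming two propositions that are established in Sections~\ref{sec:low} and~\ref{sec:positive}.
Until the end of Section~\ref{sec:positive}, Condition~\ref{cond} is in force and $\eta$ is sufficiently small in terms of $q$ and $\eps$.
Put $a:=1-\eps$.
The positive constants $c,C$, and those implicit in $O(\cdot)$, depend only on $q$ and $\eps$.

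\subsection{Preliminaries}

We write $\nm{\cdot}$ for the operator norm and $\nm{\cdot}_1$ for the trace norm.
Let $\M$ be the space of complex $q\times q$ matrices.
We regard $\cH:=\M^{\otimes n}$ as a Hilbert space with $n$ sites and inner product $\ip{f,g}=\tr f^\dagger g$.
The adjoint of an operator $O$ on $\cH$ is denoted by $O^*$.
Define
\begin{align*}
  Tf:=e^{-H/4}fe^{-H/4},\qquad y(z):=e^{zH}ye^{-zH}.
\end{align*}
The unit vector $\psi:=\rho^{1/2}$ is a multiple of $T(I)$.

We need the standard commutator expansion.
A \emph{cluster} $\gamma$ of length $m\ge0$ consists of a tree on $\{0,\dots,m\}$ in which each $t\ge1$ has a parent $\pi(t)<t$, together with sites $v_0,\dots,v_m$, not necessarily distinct.
Its \emph{root} is $v_0$, its \emph{support} is $X_\gamma:=\{v_0,\dots,v_m\}$, and its \emph{weight} is
$w(\gamma):=\frac1{m!}\prod_{t=1}^mw_{v_{\pi(t)}v_t}$.

\begin{lemma}\label{lem:cluster}
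The clusters with a given root and length $m$ have total weight at most $a^m$.
For any sites $k\ne l$,
\begin{align}\label{eq:cluster}
  \sum_{\gamma:\,k\in X_\gamma}\abs{X_\gamma}^2w(\gamma)\le C,
  \qquad
  \sum_{\gamma:\,k,l\in X_\gamma}\abs{X_\gamma}^2w(\gamma)\le C\eta .
\end{align}
If $o$ is an operator on site $j$ of $\cH$, then $ToT^{-1}=\sum_\gamma o_\gamma$, where $\gamma$ ranges over the clusters with root $j$, the term $o_\gamma$ acts on $X_\gamma$, and $\nm{o_\gamma}\le w(\gamma)\nm{o}$.
The same expansion holds for $y(z)$ if $y$ is a matrix on site $j$ and $\abs{z}\le1/2$.
\end{lemma}

\begin{proof}
There are $m!$ trees. Fix one, and sum $\prod_tw_{v_{\pi(t)}v_t}$ over the sites.
If the site at one tree vertex is prescribed, then summing out leaves one by one gives at most $a^m$.
If the sites at two tree vertices are prescribed, then bounding an edge of the path between them by $\eta$ gives at most $\eta a^{m-1}$.
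This proves the first claim, and bounds the sums in \eqref{eq:cluster} by $\sum_m(m+1)^3a^m$ and $\eta\sum_{m\ge1}(m+1)^4a^{m-1}$.

We have $T=\exp(-\frac12\sum_e\hat h_e)$, where $e$ ranges over pairs of sites and $\hat h_ef:=(h_ef+fh_e)/2$. Thus
\begin{align}\label{eq:series}
  ToT^{-1}=\sum_{m\ge0}\frac{(-1/2)^m}{m!}\sum_{e_1,\dots,e_m}[\hat h_{e_m},\dots[\hat h_{e_1},o]\dots].
\end{align}
A term vanishes unless every $e_t$ meets $\{j\}\cup e_1\cup\dots\cup e_{t-1}$.
In that case we assign it to one cluster with root $j$ and $e_t=\{v_{\pi(t)},v_t\}$.
Different terms receive different clusters, and the norm bound follows from $\nm{\hat h_e}\le w_e$.
The proof for $y(z)$ is identical.
\end{proof}

Let $B_{jk}$ be the sum of $w(\gamma)w(\gamma')$ over all pairs of clusters such that $\gamma$ has root $j$, the two supports intersect, and $k\in X_\gamma\cup X_{\gamma'}$.
Then \eqref{eq:cluster} gives
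\begin{align}\label{eq:B}
  \sum_kB_{jk}\le C,\qquad B_{jk}\le C\eta\quad\text{for }k\ne j.
\end{align}
For the second bound, note that either $X_\gamma$ contains both $j$ and $k$, or $X_{\gamma'}$ contains $k$ and a site of $X_\gamma$ other than $k$.
We also set
\begin{align*}
  \Gamma_1:=(I-W)^{-1}=\sum_{m\ge0}W^m,\qquad \Gamma:=\Gamma_1^3 .
\end{align*}
For $m\ge1$ the entries of $W^m$ are at most $\eta a^{m-1}$, so $\Gamma$ satisfies the bounds \eqref{eq:B} as well.

Next we define the mean-field state.
For a tuple $\omega=(\omega_1,\dots,\omega_n)$ of matrices, the field at site $j$ is
\begin{align*}
  b_j(\omega):=\sum_{k\ne j}\tr_k(h_{jk}\,\omega_k),
  \qquad\text{so that}\qquad
  \nm{b_j(\omega)}\le\sum_kw_{jk}\nm{\omega_k}_1 .
\end{align*}
For Hermitian $b$, let $g(b):=e^{-b}/\tr e^{-b}$.
Adding Pinsker's inequality in the two directions gives $\nm{g(b)-g(b')}_1^2\le\tr[(g(b)-g(b'))(b'-b)]$, and hence
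\begin{align}\label{eq:lipschitz}
  \nm{g(b)-g(b')}_1\le\nm{b-b'}.
\end{align}
Therefore $\omega\mapsto(g(b_j(\omega)))_j$ contracts tuples of density matrices by the factor $a$ in the norm $\max_j\nm{\omega_j}_1$.
Let $\sigma$ be its unique fixed point, which depends continuously on $H$.
Put $\theta_j:=\sigma_j^{1/2}$ and $\theta:=\bigotimes_j\theta_j\in\cH$.
Let $N_j:=I-|\theta_j\rangle\langle\theta_j|$, acting on site $j$ of $\cH$.

\subsection{A pairwise criterion for the spectral gap}

Extend $\theta_j$ to an orthonormal basis of $\M$ by vectors $\theta_x$, where $x$ ranges over an index set $\mathcal{I}_j$ of size $q^2-1$.
Let $S_j^0$ be the operator $\chi\mapsto e^{-b_j(\sigma)/4}\chi e^{-b_j(\sigma)/4}$ on site $j$.
It maps the identity matrix to a multiple of $\theta_j$.
For an operator $o$ on site $j$, put
\begin{align*}
  o^\sharp:=T(S_j^0)^{-1}o\,S_j^0T^{-1}.
\end{align*}
By Lemma~\ref{lem:cluster}, $o^\sharp$ has a cluster expansion with terms of norm $O(w(\gamma)\nm{o})$.
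For $x\in\mathcal{I}_j$, define
\begin{align*}
  a_x:=|\theta_j\rangle\langle\theta_x|,\qquad A_x:=a_x^\sharp,\qquad
  K_j:=\sum_{x\in\mathcal{I}_j}A_x^*A_x,\qquad K:=\sum_jK_j .
\end{align*}
We have $A_xA_{x'}=0$ if $x$ and $x'$ belong to the same site, and $A_xA_{x'}=A_{x'}A_x$ in all cases.
Moreover, $Kf=0$ exactly when $T^{-1}f$ is a multiple of the identity matrix.
So the kernel of $K$ is spanned by $\psi$.
Let $\gap(K)$ be the least positive eigenvalue of $K$.

The \emph{correlation matrix} is the Hermitian matrix $\cC$ with entries
\begin{align*}
  \cC_{xx'}:=\ip{\theta,[A_x,A_{x'}^*]\theta}.
\end{align*}
The next lemma is our counterpart of the criterion in \cite{GZ26}.

\begin{lemma}\label{lem:criterion}
Suppose that $N_k\preceq\delta I+C\sum_l\Gamma_{kl}K_l$ for every site $k$. Then
\begin{align*}
  \gap(K)\ge\lambda_{\min}(\cC)-O(\sqrt\delta+\sqrt\eta).
\end{align*}
\end{lemma}

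\begin{proof}
For $f\in\cH$, let $f_x:=A_xf$, and set
\begin{align*}
  F:=\sum_x\nm{f_x}_2^2=\ip{f,Kf},\qquad F':=\sum_x\ip{f_x,Kf_x}.
\end{align*}
Since $A_xf_{x'}=A_{x'}f_x$, we have
\begin{align}\label{eq:square}
  \nm{Kf}_2^2=\sum_{x,x'}\ip{f_x,A_xA_{x'}^*f_{x'}}
  =\sum_{x,x'}\ip{f_x,[A_x,A_{x'}^*]f_{x'}}+F'.
\end{align}
We estimate the cost of replacing each commutator by $\cC_{xx'}$.

Let $O$ act on a set $X$ of sites, and let $\Pi:=\prod_{k\in X}(I-N_k)$.
As $\Pi(O-\ip{\theta,O\theta})\Pi=0$, any $u,u'\in\cH$ satisfy
\begin{align*}
  \abs{\ip{u,Ou'}-\ip{\theta,O\theta}\ip{u,u'}}
  \le2\nm{O}\big(\nm{(I-\Pi)u}_2\nm{u'}_2+\nm{u}_2\nm{(I-\Pi)u'}_2\big).
\end{align*}
Also $\nm{(I-\Pi)u}_2^2\le\sum_{k\in X}\nm{N_ku}_2^2$.
Expand $[A_x,A_{x'}^*]$ into pairs of clusters, and note that only intersecting pairs contribute.
Applying these bounds to each pair and then using Cauchy--Schwarz, we find that the total cost is at most
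\begin{align}\label{eq:cost}
  CF^{1/2}\Big(\sum_j\sum_{x\in\mathcal{I}_j}\sum_kB_{jk}\nm{N_kf_x}_2^2\Big)^{1/2}.
\end{align}
Let $x\in\mathcal{I}_j$. Then $K_jf_x=0$, and $(B\Gamma)_{jl}\le C\eta$ for $l\ne j$ by \eqref{eq:B}.
The hypothesis therefore gives
\begin{align*}
  \sum_kB_{jk}\nm{N_kf_x}_2^2\le C\delta\nm{f_x}_2^2+C\eta\ip{f_x,Kf_x}.
\end{align*}
So \eqref{eq:cost} is at most $C\sqrt\delta F+C\sqrt\eta(F+F')$.
For small $\eta$, the term $F'$ in \eqref{eq:square} absorbs $C\sqrt\eta F'$.
Since $\sum_{x,x'}\cC_{xx'}\ip{f_x,f_{x'}}\ge\lambda_{\min}(\cC)F$, we obtain
\begin{align*}
  \nm{Kf}_2^2\ge\big(\lambda_{\min}(\cC)-O(\sqrt\delta+\sqrt\eta)\big)\ip{f,Kf}.
\end{align*}
Now take $f$ to be an eigenvector with eigenvalue $\gap(K)$.
\end{proof}

The two inputs to the criterion are as follows.

\begin{proposition}\label{prop:low}
There is a constant $C$ such that, for every $\delta>0$ and all $\eta\le\eta_0(q,\eps,\delta)$, every site $k$ satisfies
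$N_k\preceq\delta I+C\sum_l\Gamma_{kl}K_l$.
\end{proposition}

\begin{proposition}\label{prop:positive}
There is a constant $c>0$ such that $\lambda_{\min}(\cC)\ge c$ for all sufficiently small $\eta$.
\end{proposition}

For $y\in\mathcal{Y}_j$, define
\begin{align}\label{eq:Kprime}
  D_yf:=T[y,T^{-1}f]=y(-\tfrac14)f-fy(\tfrac14),
  \qquad K':=\sum_j\sum_{y\in\mathcal{Y}_j}D_y^*D_y .
\end{align}

\begin{proof}[Proof of Theorem~\ref{thm:poincare}]
Choose first $\delta$ and then $\eta$ small.
Lemma~\ref{lem:criterion} and the two propositions give $\gap(K)\ge c$.

Let $E_j$ be the orthogonal projection onto the identity matrix at site $j$.
Then $X-E_jX=\frac1{2q}\sum_{y\in\mathcal{Y}_j}[y,[y,X]]$.
For $x\in\mathcal{I}_j$ we have $a_xS_j^0E_j=0$, and so
\begin{align*}
  A_x=A_xT(I-E_j)T^{-1}=\frac1{2q}\sum_{y\in\mathcal{Y}_j}A_xD_y^2 .
\end{align*}
Since $\nm{A_xD_y}=O(1)$ by Lemma~\ref{lem:cluster}, this implies $K\preceq CK'$.
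Also $K'\psi=0$. Hence
\begin{align}\label{eq:gap}
  K'\succeq c\,(I-|\psi\rangle\langle\psi|).
\end{align}
The theorem is \eqref{eq:gap} evaluated at $f=\rho^{1/4}X\rho^{1/4}$, for which $\ip{\psi,f}=\tr(\rho X)$.
\end{proof}

\subsection{The algorithm}

We store a vector of $\cH$ in two registers of $n$ qudits.
Discarding the second register of $\psi$ leaves $\psi\psi^\dagger=\rho$.
The algorithm follows the kernel of $K'$ from infinite temperature by repeated measurements, as in \cite{AT03,SBBK08}.
It does not need to know $\sigma$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
After absorbing $\beta$ into $H$, take $w_{jk}=\beta$ on edges and $w_{jk}=0$ elsewhere.
Let $\Delta_0:=1/\eta$, with $\eta$ from Theorem~\ref{thm:poincare}.
Condition~\ref{cond} then holds for $sH$ for every $s\in[0,1]$.
Let $\rho_s$, $\psi_s$ and $K'_s$ be the corresponding objects.

We first implement $K'_s$.
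Apply \eqref{eq:series} to the contraction $o=\frac12[y,\cdot\,]$, and sample a term as follows.
Pick $m$ with probability $\eps a^m$.
For $t=1,\dots,m$, pick each edge $e$ that meets the current support with probability $w_e/(ta)$, and abort with the remaining probability.
This is possible because the current support has at most $t$ sites.
Starting from $o$, at step $t$ multiply either on the left by $-s\hat h_e/w_e$ or on the right by $s\hat h_e/w_e$, with equal probability.
If an aborted run counts as $0$, the resulting product of local contractions has expectation $\frac\eps2D_y$.

Discarding the runs with $m>M$ causes an error of at most $a^M$.
Running this sampler coherently, the standard rules for products and linear combinations of block encodings \cite{GSLW19} give a block encoding of $K'_s$ with normalisation $O(n)$, to any inverse polynomial accuracy, in polynomial time.
By \eqref{eq:gap}, Hamiltonian simulation \cite{GSLW19} and phase estimation then implement the measurement $\{|\psi_s\rangle\langle\psi_s|,\,I-|\psi_s\rangle\langle\psi_s|\}$ to any inverse polynomial accuracy.

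The vector $\psi_0$ is a product of $n$ maximally entangled pairs, and $\nm{\frac{\mathrm{d}}{\mathrm{d}s}\psi_s}_2\le\nm{H}\le n$.
Prepare $\psi_0$, and perform the measurements for $s=1/L,2/L,\dots,1$, where $L:=\lceil4n^2/\xi\rceil$.
Given that the earlier steps succeeded, each step fails to produce $\psi_s$ with probability at most $(n/L)^2$.
The total failure probability is at most $\xi/4$.
Implementing each measurement with error at most $\xi/(4L)$ proves the first claim.

For the second claim, use $\log Z=n\log q-\int_0^1\tr(\rho_sH)\dd s$.
The integrand is bounded by $n$ and its derivative by $n^2$.
It can be estimated to any inverse polynomial accuracy by preparing $\rho_s$ and measuring the terms of $H$.
A Riemann sum with polynomially many points gives $\log Z$ within $\xi$.
\end{proof}

\subsection{Comparison with quantum Glauber dynamics}

We consider the detailed-balanced Lindbladian of \cite{CKG23,DLL25} with single-site couplings and no frequency filter.
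For $y\in\mathcal{Y}_j$, let
\begin{align*}
  J_y:=y(-\tfrac14)=\rho^{1/4}y\rho^{-1/4},\qquad
  Y_y:=\int_{\mathbb{R}}e^{\ii tH}J_y^\dagger J_ye^{-\ii tH}\frac{\mathrm{d}t}{\cosh(2\pi t)},
\end{align*}
and define
\begin{align*}
  \cL(X):=\sum_j\sum_{y\in\mathcal{Y}_j}\Big(J_yXJ_y^\dagger-Y_y(-\tfrac14)X-XY_y(\tfrac14)\Big).
\end{align*}
In an eigenbasis of $H$, the identity
\begin{align}\label{eq:fourier}
  \int_{\mathbb{R}}\frac{e^{\ii\nu t}}{\cosh(2\pi t)}\dd t=\frac1{e^{\nu/4}+e^{-\nu/4}}
\end{align}
shows that $Y_y(-\frac14)+Y_y(\frac14)=J_y^\dagger J_y$.
So $\cL$ generates a semigroup of quantum channels.
Its jump operators have norm $O(1)$ by Lemma~\ref{lem:cluster}.

\begin{theorem}\label{thm:glauber}
Under the assumptions of Theorem~\ref{thm:poincare}, $\cL$ has spectral gap at least $c$.
Every initial state $\tau$ satisfies $\nm{e^{t\cL}(\tau)-\rho}_1\le e^{Cn-ct}$.
\end{theorem}

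\begin{proof}
Let $V_tf:=e^{\ii tH}fe^{-\ii tH}$, which is unitary on $\cH$ and fixes $\psi$.
By \eqref{eq:Kprime},
\begin{align*}
  D_y^*D_yf=J_y^\dagger J_yf+fJ_y^\dagger J_y-J_yfJ_y-J_y^\dagger fJ_y^\dagger .
\end{align*}
Decompose $y=\sum_\nu y_\nu$ with $[H,y_\nu]=\nu y_\nu$.
The coefficient of $y_\nu fy_{\nu'}$ in $J_yfJ_y+J_y^\dagger fJ_y^\dagger$ is $e^{-(\nu+\nu')/4}+e^{(\nu+\nu')/4}$.
Thus \eqref{eq:fourier} gives
\begin{align*}
  \int_{\mathbb{R}}V_tK'V_t^{-1}f\,\frac{\mathrm{d}t}{\cosh(2\pi t)}
  =\sum_{j}\sum_{y\in\mathcal{Y}_j}(Y_yf+fY_y-yfy)=-T^{-1}\cL Tf .
\end{align*}
So $-T^{-1}\cL T$ is self-adjoint, annihilates $\psi$, and has gap at least $c$ by \eqref{eq:gap}.
The mixing bound follows from $\nm{\rho^{1/4}f\rho^{1/4}}_1\le\nm{f}_2$ and $\nm{\rho^{-1/4}\tau\rho^{-1/4}}_2\le\nm{\rho^{-1}}^{1/2}\le e^{Cn}$.
\end{proof}

\section{States of low energy}\label{sec:low}

Here we prove Proposition~\ref{prop:low}, first for product vectors and then in general.

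\subsection{The Hartree flow}

Given density matrices $\omega_j=\omega_j(0)$, consider the equations
\begin{align}\label{eq:hartree}
  \omega_j'(z)=-[b_j(\omega(z)),\omega_j(z)],\qquad
  U_j'(z)=-b_j(\omega(z))U_j(z),\qquad U_j(0)=I.
\end{align}
Throughout, $\omega_j(z)$ denotes this solution, and not conjugation by $e^{zH}$.
It satisfies $\omega_j(z)=U_j(z)\omega_jU_j(z)^{-1}$.
Along the imaginary axis the evolution is unitary, so $\omega(\ii t)$ exists and consists of density matrices for all real $t$.
By induction, the $m$-th Taylor coefficient of $\omega_j$ at $\ii t$ has trace norm at most $(2a)^m$.
Thus $\omega$ is analytic in the strip $\abs{\operatorname{Re}z}<1/2$, and
\begin{align}\label{eq:strip}
  \nm{\omega_j(s+\ii t)-\omega_j(\ii t)}_1\le1,\qquad\nm{\omega_j(s+\ii t)}_1\le2
  \qquad\text{for }\abs{s}\le\tfrac14 .
\end{align}
In particular, $\nm{U_j(s)^{\pm1}}=O(1)$ for $\abs{s}\le1/4$.
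Uniqueness of solutions gives $\omega_j(-\bar z)=\omega_j(z)^\dagger$.

A \emph{product vector} is $\varphi=\bigotimes_j\varphi_j\in\cH$ with $\nm{\varphi_j}_2=1$ for all $j$.
It determines two solutions $(\omega^L,U^L)$ and $(\omega^R,U^R)$ of \eqref{eq:hartree}, with initial values $\omega_j^L=\varphi_j\varphi_j^\dagger$ and $\omega_j^R=\varphi_j^\dagger\varphi_j$.
Define an operator $S_j$ on site $j$ by
\begin{align*}
  S_j\chi:=U_j^L(-\tfrac14)^{-1}\,\chi\,U_j^R(\tfrac14).
\end{align*}
When $\varphi=\theta$, both $\omega^L(z)$ and $\omega^R(z)$ are constantly equal to $\sigma$, and $S_j=S_j^0$.
The following lemma is a version of the usual mean-field approximation (see \cite{Spo80}).

\begin{lemma}\label{lem:hartree}
If $\varphi$ is a product vector and $o$ acts on site $j$, then
\begin{align*}
  \nm{ToT^{-1}\varphi-S_joS_j^{-1}\varphi}_2\le C\sqrt\eta\,\nm{o}.
\end{align*}
\end{lemma}

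\begin{proof}
Let $(\omega,U)$ be either of the two solutions, and let $\Omega:=\bigotimes_k\omega_k(0)$.
Let $s$ be real with $\abs{s}\le1/4$, and let $y$ be a matrix on site $j$ with $\nm{y}\le1$.
Define $\Phi_{j,s}(y)\in\M$ by averaging $y(s)$ against $\omega_k(0)$ at every site $k\ne j$.
Define $\tilde\omega_j(s)$ by $\tr(\tilde\omega_j(s)y)=\tr(\Omega\,y(s))$ for all such $y$.
Both are $O(1)$ by Lemma~\ref{lem:cluster}.

Write $h_{jk}=\sum_{u\in\mathcal{Y}_j}u\otimes v_{k,u}$, where $v_{k,u}$ acts on site $k$ and has norm $O(w_{jk})$. Then
\begin{align*}
  \frac{\mathrm{d}}{\mathrm{d}s}y(s)=\sum_{k\ne j}\sum_{u\in\mathcal{Y}_j}[u,y](s)\,v_{k,u}(s).
\end{align*}
Expand the two factors into clusters with roots $j$ and $k$.
The average of a product factorises when the supports are disjoint, and the other pairs have total weight at most $B_{jk}\le C\eta$.
Therefore
\begin{align}\label{eq:approx-hartree}
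  \frac{\mathrm{d}}{\mathrm{d}s}\Phi_{j,s}(y)=\Phi_{j,s}\big([b_j(\tilde\omega(s)),y]\big)+O(\eta).
\end{align}
Taking the trace against $\omega_j(0)$ shows that $\tilde\omega$ solves the first equation in \eqref{eq:hartree} up to $O(\eta)$ at each site.
Gr\"onwall's inequality, in the maximum norm over the sites, gives $\tilde\omega_j(s)=\omega_j(s)+O(\eta)$.
A second application, to \eqref{eq:approx-hartree}, gives $\Phi_{j,s}(y)=U_j(s)^{-1}yU_j(s)+O(\eta)$.

Next, $y(s)-\Phi_{j,s}(y)=\sum_\gamma r_\gamma$, where $r_\gamma$ acts on $X_\gamma$, has norm at most $2w(\gamma)$, and averages to zero over the sites other than $j$.
If $X_\gamma\cap X_{\gamma'}=\{j\}$, then $\tr(\Omega r_\gamma^\dagger r_{\gamma'})=\tr(\Omega r_\gamma r_{\gamma'}^\dagger)=0$.
The remaining pairs have total weight $O(\eta)$ by \eqref{eq:cluster}.
It follows that
\begin{align*}
  \nm{(y(s)-U_j^L(s)^{-1}yU_j^L(s))\varphi}_2\le C\sqrt\eta,\qquad
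  \nm{\varphi(y(s)-U_j^R(s)^{-1}yU_j^R(s))}_2\le C\sqrt\eta .
\end{align*}
If $o\chi=y\chi y'$, then $ToT^{-1}\varphi=y(-\frac14)\varphi\,y'(\frac14)$, and the claim follows by replacing the two factors in turn.
Any $o$ is a sum of $O(1)$ such maps with $\nm{y}\nm{y'}=O(\nm{o})$.
\end{proof}

Put $R_j:=S_j(S_j^0)^{-1}$, so that $\nm{R_j^{\pm1}}=O(1)$.
Lemma~\ref{lem:hartree} implies
\begin{align}\label{eq:sharp}
  \nm{o^\sharp\varphi-R_joR_j^{-1}\varphi}_2\le C\sqrt\eta\,\nm{o}.
\end{align}
We call $e_j:=\nm{N_jR_j^{-1}\varphi_j}_2$ the \emph{defect} of $\varphi$ at $j$.
Since $R_ja_xR_j^{-1}\varphi_j=\ip{\theta_x,R_j^{-1}\varphi_j}R_j\theta_j$, the estimate \eqref{eq:sharp} yields
\begin{align}\label{eq:defect}
  e_j^2\le C\ip{\varphi,K_j\varphi}+C\eta .
\end{align}

\subsection{Stability of the mean-field state}

The contraction \eqref{eq:lipschitz} only applies to fields that are Hermitian and constant in time.
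The main step is to show that small defects force the flow to be almost constant.

\begin{lemma}\label{lem:stability}
Let $\varphi$ be a product vector with defects $e=(e_1,\dots,e_n)$.
Then $\nm{N_j\varphi}_2\le C(\Gamma e)_j$ for every $j$.
\end{lemma}

\begin{proof}
Let $M_j:=S_j^{-1}\varphi_j=U_j^L(-\frac14)\varphi_jU_j^R(\frac14)^{-1}$.
Then $c\le\nm{M_j}_2\le C$.
As $S_j^0M_j$ is within $e_j$ of a multiple of $\theta_j$, we can write $M_j=\mu_jI+O(e_j)$ with a scalar $\mu_j=O(1)$.
For real $t$, define
\begin{align*}
  d_j(t):=\omega_j^R(\tfrac14+\ii t)-\omega_j^L(-\tfrac14+\ii t).
\end{align*}
The identity $\omega_j^L(0)\varphi_j=\varphi_j\omega_j^R(0)$ becomes $\omega_j^L(-\frac14)M_j=M_j\omega_j^R(\frac14)$.
Hence $\abs{\mu_j}\nm{d_j(0)}_1\le Ce_j$.
Since $\abs{\mu_j}\ge c-Ce_j$ and $\nm{d_j(0)}_1\le4$, we get $\nm{d_j(0)}_1\le Ce_j$.

Subtracting the two Hartree equations gives
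\begin{align*}
  d_j'(t)=-\ii\big[b_j(\omega^R(\tfrac14+\ii t)),d_j(t)\big]-\ii\big[b_j(d(t)),\omega_j^L(-\tfrac14+\ii t)\big].
\end{align*}
By \eqref{eq:strip}, the field in the first commutator is within distance $1$ of the Hermitian matrix $b_j(\omega^R(\ii t))$.
That matrix generates a unitary conjugation, which preserves the trace norm.
So $\nm{d_j}_1$ changes at a rate of at most $2\nm{d_j}_1+4\sum_kw_{jk}\nm{d_k}_1$, and
\begin{align}\label{eq:seam}
  \nm{d_j(t)}_1\le C\big(\exp(\abs{t}(2I+4W))\,e\big)_j .
\end{align}
Taking adjoints, we also have $\omega_j^R(-\frac14+\ii t)-\omega_j^L(\frac14+\ii t)=d_j(t)^\dagger$.
In other words, the two strips $\abs{\operatorname{Re}z}\le1/4$ glue into a cylinder of circumference $1$, with jumps $d$ and $d^\dagger$ along the seams.

Let $\kappa(z):=\pi^2/\sin^2(\pi z)$.
It has period $1$, equals $z^{-2}+O(1)$ near $0$, and is $O(e^{-2\pi\abs{\operatorname{Im}z}})$ away from the integers.
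Integrate $\kappa(z)\omega_j^R(z)+\kappa(z+\frac12)\omega_j^L(z)$ around the strip $\abs{\operatorname{Re}z}\le1/4$.
The only pole is at $0$, and the residue theorem gives
\begin{align*}
  (\omega_j^R)'(0)=\frac1{2\pi}\int_{\mathbb{R}}\Big(\kappa(\tfrac14+\ii t)\,d_j(t)-\kappa(-\tfrac14+\ii t)\,d_j(t)^\dagger\Big)\dd t .
\end{align*}
The decay of $\kappa$ beats the growth in \eqref{eq:seam}, because $2\pi>6$. Indeed, entrywise,
\begin{align*}
  \int_0^\infty e^{-2\pi t}\exp(t(2I+4W))\dd t=\sum_{m\ge0}\frac{(4W)^m}{(2\pi-2)^{m+1}}\le\Gamma_1 .
\end{align*}
Thus $\nm{(\omega_j^R)'(0)}_1\le C(\Gamma_1e)_j$.
Exchanging the two solutions gives the same bound for $\omega^L$.

Let $r_j:=(\Gamma_1^2e)_j$, and note that $e\le r$ and $Wr\le r$ entrywise.
Differentiating \eqref{eq:hartree} shows that both solutions satisfy $\nm{\omega_j''}_1\le4\nm{\omega_j'}_1+4\sum_kw_{jk}\nm{\omega_k'}_1$ on $[-\frac14,\frac14]$.
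As $\exp(W)\le\Gamma_1$ entrywise, it follows that $\omega_j'=O(r_j)$ on this interval.
Together with $d_j(0)=O(e_j)$, this gives
\begin{align*}
  \omega_j^L(s)=\omega_j^R(0)+O(r_j),\qquad\omega_j^R(s)=\omega_j^R(0)+O(r_j)\qquad\text{for }\abs{s}\le\tfrac14 .
\end{align*}
Put $b_j:=b_j(\omega^R(0))$, which is Hermitian.
Then $U_j^L(-\frac14)^{-1}$ and $U_j^R(\frac14)$ both equal $e^{-b_j/4}+O(r_j)$.
Hence $\varphi_j=S_jM_j=\mu_je^{-b_j/2}+O(r_j)$.
Since $\varphi_j$ is a unit vector, there is a scalar $\zeta_j$ of modulus $1$ with
\begin{align}\label{eq:almost-gibbs}
  \varphi_j=\zeta_j\,g(b_j)^{1/2}+O(r_j),\qquad\text{and so}\qquad\omega_j^R(0)=g(b_j)+O(r_j).
\end{align}

Finally, let $u_j:=\nm{\omega_j^R(0)-\sigma_j}_1$.
By \eqref{eq:lipschitz} and \eqref{eq:almost-gibbs}, we have $u\le Wu+Cr$, and thus $u\le C\Gamma e$.
Consequently $\nm{b_j-b_j(\sigma)}\le(Wu)_j\le C(\Gamma e)_j$.
The map $b\mapsto g(b)^{1/2}$ is Lipschitz on Hermitian matrices of norm at most $1$.
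So \eqref{eq:almost-gibbs} gives $\varphi_j=\zeta_j\theta_j+O((\Gamma e)_j)$, as required.
\end{proof}

\subsection{Reduction to product vectors}

Measuring a small random set of sites makes the remaining sites of a typical cluster almost independent.
This is the argument of \cite{BH16}, applied to trees instead of edges.

\begin{lemma}\label{lem:pinning}
Let $\delta>0$ and $\eta\le\eta_0(q,\eps,\delta)$.
For every unit vector $f\in\cH$, there is a random product vector $\varphi$ such that
$\abs{\ip{f,Of}-\Ex\ip{\varphi,O\varphi}}\le\delta$
for all $O\in\{N_1,\dots,N_n,K_1,\dots,K_n\}$.
\end{lemma}

\begin{proof}
Fix an informationally complete measurement on the Hilbert space $\M$ with finitely many outcomes.
Let $Z_1,\dots,Z_n$ be the outcomes when it is applied to all sites of $f$.
Set $p_0:=\eta^{1/3}$, pick $p$ uniformly from $[0,p_0]$, and include each site in a set $\Lambda$ independently with probability $p$.
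Write $\mathrm{H}$ for Shannon entropy and $\mathrm{I}$ for mutual information.
For any set $Y$ of sites,
\begin{align*}
  -\frac{\mathrm{d}}{\mathrm{d}p}\Ex\big[\mathrm{H}(Z_Y\mid Z_\Lambda)\,\big|\,p\big]
  =\frac1{1-p}\sum_k\Ex\big[\mathrm{I}(Z_k;Z_Y\mid Z_\Lambda)\,\big|\,p\big].
\end{align*}
Integrating over $p$ gives
\begin{align}\label{eq:information}
  \sum_k\Ex\mathrm{I}(Z_k;Z_Y\mid Z_\Lambda)\le C\abs{Y}/p_0 .
\end{align}

Now measure only the sites in $\Lambda$.
Replace the conditional state of the other sites by the product of its one-site marginals, and put an arbitrary product state on $\Lambda$.
The average $\tau$ of the resulting states is a mixture of product vectors, and this mixture defines $\varphi$.

Fix an integer $L$, and let $X=\{v_0,\dots,v_m\}$ with $m\le2L$.
On $X$, the marginals of $\tau$ and $|f\rangle\langle f|$ differ in trace norm by at most
\begin{align}\label{eq:marginal}
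  2(m+1)p_0+C_L\Big(\sum_{t=1}^m\Ex\mathrm{I}(Z_{v_t};Z_{v_0},\dots,Z_{v_{t-1}}\mid Z_\Lambda)\Big)^{1/2},
\end{align}
where $C_L$ may also depend on $L$.
The first term accounts for the event $\Lambda\cap X\ne\emptyset$.
Outside that event, the conditional states on $X$ average to the marginal of $f$.
By informational completeness, the distance between a conditional state and the product of its marginals is at most $C_L$ times the distance between their outcome distributions.
Pinsker's inequality, the chain rule and Jensen's inequality then give the second term.
Repeated sites only add nonnegative summands.

By Lemma~\ref{lem:cluster}, $K_j$ is a sum over pairs of clusters with root $j$.
The pairs in which either length exceeds $L$ contribute $O(a^L)$ in norm.
Glue each other pair at the root, obtaining a tree with $m\le2L$ edges in which parents precede children.
Fix this tree, and sum over $v_1,\dots,v_m$ with weights $\prod_tw_{v_{\pi(t)}v_t}$, whose total is at most $1$.
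The weighted sum of the $t$-th information term in \eqref{eq:marginal} is at most $C_L\eta/p_0$.
To see this, sum out the sites after $v_t$, bound $w_{v_{\pi(t)}v_t}$ by $\eta$, and apply \eqref{eq:information} to the sum over $v_t$.
By Cauchy--Schwarz, the error for $K_j$ is at most $Ca^L+C_L\eta^{1/3}$.
The error for $N_j$ is at most $2p_0$.
Choose first $L$ large and then $\eta$ small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:low}]
By Lemma~\ref{lem:stability}, Cauchy--Schwarz and \eqref{eq:defect}, every product vector satisfies
\begin{align*}
  \ip{\varphi,N_k\varphi}\le C\sum_l\Gamma_{kl}\ip{\varphi,K_l\varphi}+C\eta .
\end{align*}
Apply Lemma~\ref{lem:pinning} with accuracy $\delta'$.
As $\Gamma$ has bounded row sums, the same inequality holds for every unit vector, with an additional error $O(\delta')$.
Take $\delta'$ and $\eta$ small enough that the two errors add up to at most $\delta$.
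\end{proof}

\section{Positivity of the correlation matrix}\label{sec:positive}

We prove Proposition~\ref{prop:positive} without computing $\cC$.
An eigenvalue close to zero would give a perturbation of $\theta$ whose defects are too small for Lemma~\ref{lem:stability}.

In this section $\abs{v}$ is the maximum norm of a vector.
A scalar matrix is said to be $O(\alpha)$ if all its absolute row and column sums are $O(\alpha)$.
Consider a family $(O_x)$ of operators of the form $O_x=o_x^\sharp$, or the adjoints of such a family, where $o_x$ acts on the site of $x$ and $\nm{o_x}\le1$.
Define two matrices by
\begin{align*}
  O^+_{xx'}:=\ip{\theta,O_xa_{x'}^*\theta},\qquad O^-_{xx'}:=\ip{a_{x'}^*\theta,O_x\theta}.
\end{align*}
A cluster contributes to these entries only if its support contains the site of $x'$.
Hence $O^\pm=O(1)$ by \eqref{eq:cluster}.
Let $P:=A^+$ and $Q:=A^-$.

\begin{lemma}\label{lem:linear}
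There are matrices $M_1,M_2=O(1)$ such that
\begin{align*}
  \cC=PP^*-QQ^*+O(\eta),\qquad PQ^{\top}-QP^{\top}=O(\eta),\qquad PM_1+QM_2=I+O(\sqrt\eta).
\end{align*}
\end{lemma}

\begin{proof}
We claim that any two families $(O_x)$ and $(\tilde O_x)$ as above satisfy
\begin{align}\label{eq:commutator}
  \big(\ip{\theta,[O_x,\tilde O_{x'}]\theta}\big)_{x,x'}
  =O^+(\tilde O^-)^{\top}-O^-(\tilde O^+)^{\top}+O(\eta).
\end{align}
Between the two factors of each product, insert the projections onto the spaces where $\sum_kN_k$ equals $0$, equals $1$, and is at least $2$.
The first projection cancels in the commutator.
The second space has the orthonormal basis $(a_x^*\theta)_x$, and it gives the main terms.
For the third, a pair of clusters contributes only if the supports share at least two sites.
When either root is fixed, such pairs have total weight $O(\eta)$ by \eqref{eq:cluster}.
This proves \eqref{eq:commutator}.

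Take $O_x=A_x$.
The choice $\tilde O_x=A_x^*$ gives the first identity, and $\tilde O_x=A_x$ gives the second.
For the third, take $\tilde O_x=(a_x^*)^\sharp$.
The commutator then vanishes for different sites, and equals $[a_x,a_{x'}^*]^\sharp$ for the same site.
By \eqref{eq:sharp} with $\varphi=\theta$, its expectation is $\mathbf{1}\{x=x'\}+O(\sqrt\eta)$.
\end{proof}

\begin{lemma}\label{lem:nondegenerate}
Every complex vector $v$ satisfies $\abs{v}\le C\abs{Pv+Q\bar v}$.
\end{lemma}

\begin{proof}
By real scaling, assume that $\abs{v}=1$.
For small $t>0$, let $\varphi_j$ be the normalisation of $\theta_j+t\sum_{x\in\mathcal{I}_j}v_x\theta_x$.
Then $\max_j\nm{N_j\varphi}_2\ge t/2$.

If $O$ acts on a set $X$, the second derivative of $\ip{\varphi,O\varphi}$ in $t$ is $O(\abs{X}^2\nm{O})$.
Also $\ip{\theta,A_x\theta}=O(\sqrt\eta)$ by \eqref{eq:sharp}.
Taylor's formula and \eqref{eq:cluster} therefore give
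\begin{align*}
  \ip{\varphi,A_x\varphi}=t(Pv+Q\bar v)_x+O(t^2+\sqrt\eta).
\end{align*}
On the other hand, for $x\in\mathcal{I}_j$, the estimate \eqref{eq:sharp} gives
\begin{align*}
  \ip{\varphi,A_x\varphi}=\ip{\varphi_j,R_j\theta_j}\ip{\theta_x,R_j^{-1}\varphi_j}+O(\sqrt\eta).
\end{align*}
Both Hartree solutions start within $O(t)$ of $\sigma$ at every site, so Gr\"onwall's inequality gives $R_j=I+O(t)$.
Thus $\abs{\ip{\varphi_j,R_j\theta_j}}\ge1/2$ for small $t$.
Comparing the two displays, we get $e_j\le C(t\abs{Pv+Q\bar v}+t^2+\sqrt\eta)$ for all $j$.
By Lemma~\ref{lem:stability},
\begin{align*}
  t/2\le C\big(t\abs{Pv+Q\bar v}+t^2+\sqrt\eta\big).
\end{align*}
Fixing $t$ to be a small constant, we obtain $\abs{Pv+Q\bar v}\ge c$ for all small $\eta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:positive}]
Given a vector $u$, let $v:=P^*u-Q^{\top}\bar u$.
By Lemma~\ref{lem:linear},
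\begin{align*}
  Pv+Q\bar v=(PP^*-QQ^*)u-(PQ^{\top}-QP^{\top})\bar u=\cC u+O(\eta\abs{u}).
\end{align*}
Lemma~\ref{lem:nondegenerate} then gives $\abs{P^*u-Q^{\top}\bar u}\le C(\abs{\cC u}+\eta\abs{u})$.
Replacing $u$ by $\ii u$ gives the same bound on $\abs{P^*u+Q^{\top}\bar u}$.
Hence the bound holds for $\abs{P^*u}$ and for $\abs{Q^*u}=\abs{Q^{\top}\bar u}$.
The adjoint of the last identity in Lemma~\ref{lem:linear} now yields
\begin{align*}
  \abs{u}\le C\big(\abs{P^*u}+\abs{Q^*u}+\sqrt\eta\abs{u}\big)\le C\big(\abs{\cC u}+\sqrt\eta\abs{u}\big).
\end{align*}
For small $\eta$ this gives $\abs{\cC u}\ge c\abs{u}$.
So $\cC$ has no eigenvalue in $(-c,c)$.

This conclusion holds, with the same $c$, for every Hamiltonian $sH$ with $s\in[0,1]$.
The eigenvalues of $\cC$ do not depend on the choice of the bases $(\theta_x)$, and they are continuous in $s$.
At $s=0$ we have $A_x=a_x$ and $\cC=I$.
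No eigenvalue can cross $(-c,c)$, so all of them are at least $c$ at $s=1$.
\end{proof}

\section{Hardness above the threshold}

We use the following theorem of Sly and Sun \cite{SS14} and of Galanis, \v{S}tefankovi\v{c} and Vigoda \cite{GSV16}.
If $\Delta\ge3$ and $(\Delta-1)\tanh\beta>1$, then a fully polynomial approximation scheme for
\begin{align*}
  Z(G)=\sum_{s\in\{\pm1\}^V}\exp\Big(-\beta\sum_{jk\in E}s_js_k\Big)
\end{align*}
on graphs of maximum degree $\Delta$ solves an \NP{}-hard problem, through a randomised polynomial-time reduction.

\begin{proof}[Proof of Proposition~\ref{prop:hard}]
Take $h_{jk}=\operatorname{diag}(1,-1)\otimes\operatorname{diag}(1,-1)$ on every edge.
The quantum partition function is then $Z(G)$, so the second task is hard.

Suppose that the Gibbs state can be prepared for every graph of maximum degree at most $\Delta$.
Measuring it in the standard basis gives an approximate sample $s$ from the Ising model.
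For an edge $jk$, the ratio $Z(G-jk)/Z(G)$ is the expectation of $e^{\beta s_js_k}\in[e^{-\beta},e^{\beta}]$.
It can therefore be estimated to any inverse polynomial relative error.
Deleting the edges one at a time and multiplying the estimates approximates $2^n/Z(G)$.
Hence the first task is hard as well.
\end{proof}

\end{document}
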